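\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}

\begin{document}

\title{Punctured-torus bundles and Seifert Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Seifert filling slope and a toroidal filling slope on a hyperbolic knot manifold have distance at most $5$, unless the manifold is the figure eight knot exterior. This was conjectured by Gordon. Boyer, Gordon and Zhang proved it for all manifolds other than punctured-torus bundles and semi-bundles with at least three punctures. We treat these using the homology of cyclic and dihedral covers, sutured manifold hierarchies invariant under an involution, and the structure of manifolds with small cusps.
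\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a \emph{hyperbolic knot manifold}: a compact, connected, orientable $3$-manifold with torus boundary whose interior is hyperbolic of finite volume. We write $M(\alpha)$ for the Dehn filling along a slope $\alpha$, and $\Delta(\alpha,\beta)$ for the geometric intersection number of two slopes. A slope is \emph{exceptional} if its filling is not hyperbolic. The filling is then reducible, toroidal, or \emph{small Seifert}, that is, Seifert fibred over a sphere with at most three cone points.

\begin{conj}[Gordon]\label{conj1}
Two exceptional slopes on $\partial M$ have distance at most $5$, unless $M$ is one of four specific fillings of the Whitehead link exterior.
\end{conj}

The distance is always at most $8$ \cite{LM}, and there can be only finitely many counterexamples \cite{Ag2}. The conjecture is known when $b_1(M)\ge2$ \cite{BGZ1}, and when neither filling is small Seifert \cite{GL,Oh,Wu2,Go}. Boyer, Gordon and Zhang devoted three papers to the following part of it.

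\begin{conj}[Gordon]\label{conj2}
If $M(\alpha)$ is Seifert fibred, $M(\beta)$ is toroidal and $\Delta(\alpha,\beta)>5$, then $M$ is the figure eight knot exterior.
\end{conj}

An essential torus in $M(\beta)$ gives an essential punctured torus in $M$. The main theorem of \cite{BGZ3} is that $\Delta(\alpha,\beta)\le5$ if the minimal number of punctures is at least three and the punctured torus is neither a fibre nor a semi-fibre. The cases of one and two punctures are settled in \cite{BGZ4} and \cite{BGZ5}. What remained were fibres and semi-fibres with at least three punctures \cite[Corollary 1.3]{BGZ5}. The characteristic subsurfaces of such a surface never shrink, so the method of \cite{BGZ3} gives no bound. We deal with this case, and so prove Conjecture \ref{conj2}.

In the remaining case $M(\beta)$ is a torus bundle or semi-bundle. Usually the homology of a cyclic or dihedral cover of $M(\alpha)$ gives a contradiction. It does not when the monodromy has order $r=3,4$ or $6$. We then pass to the $r$-fold cover of $M$, whose $\beta$-filling is the $3$-torus, and compare a sutured manifold hierarchy of this cover with the lift of an immersed torus in $M(\alpha)$. In the main case this gives $\Delta(\alpha,\beta)\le r$.

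Hierarchies which avoid one boundary torus are due to Gabai \cite{Ga2}, and the index we use is Scharlemann's \cite{Sc}. For one torus and an embedded surface, the resulting inequality is due to Lackenby \cite{La1}; see also \cite{BT}. We need it for singular surfaces and several tori, and the extension to several tori uses an involution. The last cases rest on Agol's theorem on bicuspid groups \cite{Ag2}, on the computer-assisted results of \cite{GHMTY,LM,MP}, and on a torsion calculation in the manner of Kadokami \cite{Ka}.

\section{Basic assumptions and statement of main result}

\begin{thm}\label{main}
Let $M$ be a hyperbolic knot manifold other than the figure eight knot exterior. If $M(\alpha)$ is Seifert fibred and $M(\beta)$ is toroidal, then $\Delta(\alpha,\beta)\le5$.
\end{thm}

The bound is attained by infinitely many manifolds \cite[\S2]{BGZ5}.

\begin{cor}\label{cor}
In any counterexample to Conjecture \ref{conj1}, both fillings are atoroidal small Seifert manifolds.
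\end{cor}

Write $\Delta=\Delta(\alpha,\beta)$. Theorem \ref{main} is known when $b_1(M)\ge2$ \cite{BGZ1}, when $M(\alpha)$ is reducible or toroidal \cite[Proposition 3.3, Theorem 1.2]{BGZ4}, and when $M(\alpha)$ is a lens space or prism manifold \cite[Theorem 1.8]{BGZ5}. This justifies our first assumption. The results of \cite{BGZ3,BGZ4,BGZ5} recalled above justify the second.

\begin{assump}\label{A1}
$b_1(M)=1$, and $M(\alpha)$ is Seifert fibred over $S^2(a_1,a_2,a_3)$, where each $a_i\ge2$ and at most one $a_i$ equals $2$.
\end{assump}

\begin{assump}\label{A2}
$M$ has a fibre or semi-fibre $F$ of slope $\beta$ which is a torus with $m\ge3$ punctures.
\end{assump}

Thus
\[
\pi_1M(\alpha)=\langle x_1,x_2,x_3,h : h\text{ central},\ x_i^{a_i}=h^{b_i},\ x_1x_2x_3=1\rangle,\qquad \gcd(a_i,b_i)=1.
\]
Let $P=\pi_1\partial M$, and let $K\in\pi_1M(\beta)$ be the class of the core of the filling solid torus. Since $\alpha$ maps to $K^{\pm\Delta}$, every quotient of $\pi_1M(\beta)$ which kills $K^\Delta$ is a quotient of $\pi_1M(\alpha)$.

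We use three standard facts.
\begin{itemize}
\item[(a)] If a closed essential surface $S$ in a hyperbolic knot manifold compresses in two fillings at distance at least $2$, then an annulus joins $S$ to a slope at distance $1$ from both (\cite{Wu1} and \cite[Theorem 2.4.3]{CGLS}).
\item[(b)] If a closed Seifert manifold with orientable base contains an incompressible surface of genus at least $2$, then the surface is non-separating and the Euler number is zero.
\item[(c)] The maximal cusp of $M$ has volume at most $18/\Delta$, since exceptional slopes have length at most $6$ \cite{Ag1,La2}.
\end{itemize}

Section \ref{covers} concerns the homology of covers. In \S\ref{notflat} it is used to reduce to monodromy of order $3$, $4$ or $6$, and in \S\ref{translation} to reduce to the case that $K$ acts on the plane as a rotation. Section \ref{hier} constructs the hierarchies and \S\ref{generic} applies them. The cases they leave are treated in \S\ref{six} and \S\ref{seven}.

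\section{Homology of covers}\label{covers}

\begin{lemma}\label{char}
Let $Z$ be a closed Seifert manifold over a sphere with cone points. If a character $\chi:\pi_1Z\to\C^*$ kills the regular fibre and is non-trivial on at least three cone point generators, then $H^1(Z;\C_\chi)\ne0$.
\end{lemma}

\begin{proof}
Suppose $\chi$ is non-trivial on exactly $n$ of them. The orbifold group has the same twisted $H^1$ as an $n$-punctured sphere, which has dimension $n-2$, and inflation to $\pi_1Z$ is injective.
\end{proof}

Let $E$ be $\Z=\langle t\rangle$, or the infinite dihedral group $D_\infty$ with translation subgroup $\langle t\rangle$. Suppose that $\rho:\pi_1M(\beta)\to E$ is onto, that $\ker\rho\cong\Z^n$, and that $\rho(K)=t^j$ with $j\ge1$. Put $p=j\Delta$, and let $N\to M(\alpha)$ be the cover with group $E/\langle t^p\rangle$.

\begin{lemma}\label{module}
For any field $\F$, there is a $t$-invariant subspace $U\subseteq H_1(N;\F)$, fixed pointwise by $t^j$, such that $H_1(N;\F)/U$ is a quotient of the $\F[t^{\pm1}]$-module $H_1(\ker\rho;\F)$.
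\end{lemma}

\begin{proof}
Let $M_\infty$ be the cover of $M$ with group $E$. Its boundary consists of open annuli whose cores are lifts of $\beta$. The subgroup $\langle t^j\rangle$ is normal in $E$, so it is the stabiliser of each annulus, and it fixes the classes of the cores. The quotient of $H_1(M_\infty;\F)$ by these classes is $H_1(\ker\rho;\F)$. The group $\pi_1(M_\infty/\langle t^p\rangle)$ is generated by $\pi_1M_\infty$ and a lift of $\alpha$. Hence $H_1(M_\infty;\F)\to H_1(N;\F)$ is onto, and we let $U$ be spanned by the images of the cores.
\end{proof}

\begin{lemma}\label{cones}
Suppose that the base orbifold of $N$ is a sphere, and that $t$ cyclically permutes $p$ of its cone points, of order greater than $1$. Then $j(\Delta-1)\le n+1$.
\end{lemma}

\begin{proof}
Let $\ell$ be a prime dividing this order. Forgetting the other cone points gives an equivariant surjection of $H_1(N;\F_\ell)$ onto $V=\F_\ell[t]/(1+t+\dots+t^{p-1})$. The cokernel of $t^j-1$ on $V$ has dimension at most $j$, so its rank is at least $p-1-j$. By Lemma \ref{module} its rank is at most $n$.
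\end{proof}

\section{Proof of Theorem \ref{main} unless the monodromy has order $3$, $4$ or $6$}\label{notflat}

The two propositions of this section use only Assumption \ref{A1}.

\begin{prop}\label{dihedral}
Suppose that $\rho:\pi_1M(\beta)\to D_\infty$ is onto with kernel $\Z^n$. If $\Delta\ge3$, then $\rho(K)=t^{\pm j}$, where $j\geq1$ and $j(\Delta-1)\le n+1$.
\end{prop}

\begin{proof}
A surjection $\pi_1M(\alpha)\to D_\infty$ would kill $h$ and send the $x_i$ to torsion elements with product $1$. One of these would be trivial and the other two equal, which is absurd. So $\rho(K)\ne1$.

Suppose that $\rho(K)$ is a reflection. Then $\pi_1M$ acts on a line with $P$ fixing a vertex, so $M$ contains a closed essential surface $S$ with $\rho(\pi_1S)=1$. It has genus at least $2$, so it compresses in $M(\beta)$, whose group is solvable. It separates because $b_1(M)=1$, so by (b) it compresses in $M(\alpha)$. By (a), a slope at distance $1$ from $\beta$ is homotopic into $S$. But such a slope maps to $K^{\pm1}$, a contradiction.

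So we may take $\rho(K)=t^j$ with $j\ge1$, and $\pi_1M(\alpha)$ maps onto the dihedral group of order $2p$, where $p=j\Delta\ge3$. The image of $h$ is a rotation of order at most $2$. Exactly two of the $x_i$, say $x_1$ and $x_2$, map to reflections. The relation $x_1^{a_1}=h^{b_1}$ shows that $a_1$ is even. Then $b_1$ is odd, and the same relation shows that $h$ maps to $1$. Therefore $x_3$ maps to a rotation of order $p$, and the base of $N$ is a sphere. For $i=1,2$ it has $p$ points of order $a_i/2$, permuted cyclically by $t$. One of these orders exceeds $1$, and Lemma \ref{cones} applies.
\end{proof}

\begin{prop}\label{anosov}
Suppose that $M(\beta)$ is a torus bundle with Anosov monodromy $A$, and that $K$ winds $j$ times around its base. Then $\Delta\le4$, and $\Delta\le2$ if $j\ge2$.
\end{prop}

\begin{proof}
We have $j\ge1$ because $b_1(M)=1$. Suppose that $\Delta\ge5$, or that $j\ge2$ and $\Delta\ge3$. Write $\pi_1M(\beta)=L\rtimes_A\langle t\rangle$ with $L=\Z^2$, and $K=vt^j$. Then $K^\Delta=(Bv)t^p$, where $p=j\Delta$ and $B=(A^p-1)(A^j-1)^{-1}$. So $(L/BL)\rtimes\Z/p$ is a quotient of $\pi_1M(\alpha)$.

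We claim that $h$ maps to $0$ in $\Z/p$. Otherwise, as $h$ is central, $(A^f-1)L\subseteq BL$ for some $f$ with $1\le f\le p/2$. Hence $|\det B|\le|\det(A^f-1)|$. Let $y^2$ be the spectral radius of $A$, so that $y\ge(1+\sqrt5)/2$ and
\[
(y^k-y^{-k})^2\le|\det(A^k-1)|\le(y^k+y^{-k})^2\qquad(k\ge1).
\]
We obtain $y^p-y^{-p}\le(y^j+y^{-j})(y^{p/2}+y^{-p/2})$. With $x=y^j$, this reads $x^{\Delta/2}-x^{-\Delta/2}\le x+x^{-1}$. That is false if $\Delta\ge5$, since $x-x^{-1}\ge1$. It is also false if $\Delta\ge3$ and $j\ge2$, since then $x>2.6$. The claim follows.

By Lemma \ref{module}, each eigenvalue of $t$ on $H_1(N;\C)$ is a $j$-th root of unity or an eigenvalue of $A$. None is a primitive $p$-th root of unity, so by Lemma \ref{char} some $x_i$ maps to $0$ in $\Z/p$. The other two map to generators. The base of $N$ is therefore a sphere with $p$ points of order $a_i$ permuted cyclically. Lemma \ref{cones} gives $j(\Delta-1)\le3$, a contradiction.
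\end{proof}

If $F$ is a semi-fibre, Proposition \ref{dihedral} applies with $n=2$ and $j=m/2\ge2$, so $\Delta\le2$. Let $F$ be a fibre, and let $A\in SL_2(\Z)$ be the monodromy of $M(\beta)$. Its trace is not $2$, because $b_1(M)=1$. If $A$ is Anosov, then $\Delta\le2$. If its trace is $-2$, choose a surjection $\xi:L\to\Z$ with $\xi A=-\xi$. Sending $vt^k$ to $x\mapsto(-1)^kx+\xi(v)$ maps $\pi_1M(\beta)$ onto $D_\infty$ with kernel $\Z^2$, so $\Delta\le4$. It remains to derive a contradiction from the following.

\begin{assump}\label{A3}
$F$ is a fibre, $A$ has order $r\in\{3,4,6\}$, and $\Delta\ge6$.
\end{assump}

Let $u:\pi_1M\to\Z$ be dual to $F$, so that $u(P)=m\Z$. The characteristic polynomial $\Phi$ of $A$ has $\Phi(1)=3,2,1$ for $r=3,4,6$. The monodromy of $M$ has characteristic polynomial $\Phi(t)(t^m-1)/(t-1)$ on $H_1(F)$. Hence the torsion subgroup of $H_1(M)$ has order $\Phi(1)m$, and
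\begin{equation}\label{order}
|H_1(M(\alpha))|=\Phi(1)\,m^2\Delta .
\end{equation}
In particular $M(\alpha)$ has non-zero Euler number. By (b), no finite cover of it contains a closed incompressible surface of genus at least $2$.

Identify $L$ with $\Z[\omega]$, where $A$ is multiplication by a primitive $r$-th root of unity $\omega$. The group $\Gamma=\pi_1M(\beta)/\langle t^r\rangle=L\rtimes\Z/r$ acts on $\C$ by isometries. Let $Y\to M$ be the $r$-fold cyclic cover determined by $u$. It has $s=\gcd(m,r)$ boundary tori. The slope $\beta$ lifts to each of them, and filling along these lifts gives the $3$-torus.

\section{Proof of Theorem \ref{main} when $r$ divides $m$}\label{translation}

Here $K$ maps to a translation $v\in L\subset\Gamma$.

Suppose first that $v=0$. Then $\pi_1M\to\Gamma$ kills $P$. Any subgroup generated by $P$ and one further element has cyclic image in $\Gamma$, and so has infinite index. Agol \cite{Ag2} showed that some such subgroup has finite index whenever the maximal cusp has volume less than $\pi$. This contradicts (c).

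Now suppose that $v\ne0$. We first show that $H^1(M(\alpha);\C_\omega)=0$, where $\C_\omega$ is the module given by $\omega^u$. The space $H^1(M(\beta);\C_\omega)$ is spanned by the translation cocycle $z$ of the action on $\C$. The module is trivial over $P$, and $z(\alpha)=\pm\Delta v\ne0$. By duality the image of $H^1(M;\C_\omega)$ in $H^1(\partial M;\C)$ is a line, so it is spanned by $z|_P$. A class on $M(\alpha)$ vanishes on $\alpha$, and therefore on $P$. It thus extends over $M(\beta)$ and is a multiple of $z$, so it is zero.

Put $\Lambda=L/\Delta vL$, and consider the surjection $\psi:\pi_1M(\alpha)\to\Lambda\rtimes\Z/r$. The group $\Z/r$ acts faithfully on $\Lambda$, so the central element $\psi(h)$ lies in $\Lambda$. It is annihilated by $1-\omega$, and hence by $r$. By Lemma \ref{char} and the previous paragraph, some $x_i$ maps into $\Lambda$, say $\psi(x_3)=w$. Then $\psi(x_1)$ and $\psi(x_2)$ have order $r$ and project to generators of $\Z/r$. From $x_1^{a_1}=h^{b_1}$ we get $r\mid a_1$. So $b_1$ is prime to $r$, and $\psi(h)=1$. It follows that $w$ generates $\Lambda$ as a $\Z[\omega]$-module.

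Up to sign there are at most six elements $\omega^iv,\omega^iw\in\Lambda$, and each has order at least $\Delta\ge6$. Each is killed by at most a sixth of the characters of $\Lambda$, and the trivial character kills them all. So some character $\chi$ kills none of them.

Let $Z$ be the $r$-fold cover of $M(\alpha)$ obtained by filling $Y$. Its base is a sphere with $r\ge3$ cone point generators mapping to the elements $\omega^iw$. So $H^1(Z;\C_\chi)\ne0$ by Lemma \ref{char}. On the other hand, $\chi$ is non-trivial on each boundary torus of $Y$, and it extends over both fillings. All these tori and solid tori are therefore acyclic, and
\[
H^1(Z;\C_\chi)\cong H^1(Y;\C_\chi)\cong H^1(T^3;\C_\chi)=0 .
\]
This contradiction allows us to assume from now on that $s<r$.

\section{Hierarchies which avoid the boundary}\label{hier}

In this section $Y$ is any compact orientable hyperbolic $3$-manifold bounded by tori $T_1,\dots,T_s$. All involutions are free and preserve orientation. We use the terminology of \cite{Ga1}.

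\begin{prop}\label{index}
Let $\xi\in H^1(Y)$ be non-zero and vanish on each $T_i$. Suppose either that $s=1$, or that some involution $\sigma$ preserves each $T_i$ and satisfies $\sigma^*\xi=-\xi$. Then there are slopes $\delta_i$ on $T_i$, and a non-empty closed surface $\Sigma\subset Y$ with components of genus at least $2$, with the following properties.

$(1)$ $\Sigma$ is incompressible in $Y(\gamma_1,\dots,\gamma_s)$ whenever $\gamma_i\ne\delta_i$ for all $i$.

$(2)$ Let $Q$ be a compact orientable surface whose components have negative Euler characteristic, and let $f:(Q,\partial Q)\to(Y,\partial Y)$ be $\pi_1$-injective on each component. Then the geometric intersection numbers of the curves of $f(\partial Q)$ with the $\delta_i$ sum to at most $-\chi(Q)$.
\end{prop}

We need three lemmas. The first two use least area surfaces, which may be taken in the PL sense of \cite{JR}. Let $D$ be compact, orientable and irreducible, with boundary a union of incompressible tori. Give it a $\sigma$-invariant metric which is flat on the boundary. Call a surface \emph{optimal} if it has least area among the norm-minimising surfaces in its class which meet each boundary torus in coherently oriented geodesics.

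\begin{lemma}\label{invariant}
If $y\in H^1(D)$ and $\sigma^*y=-y$, then $2y$ is dual to an optimal surface $T$ with $\sigma T=-T$, no component of which is invariant.
\end{lemma}

\begin{proof}
If $T_0$ is optimal for $y$, so is $-\sigma T_0$. If they crossed, oriented cut-and-paste would give two surfaces dual to $y$ with the same total Euler characteristic and, after rounding corners, smaller total area. So their components are disjoint or equal. Take their union, replacing each common component by two parallel copies.
\end{proof}

\begin{lemma}\label{step}
Let $(G,\gamma)$ be a connected taut sutured manifold with $\chi(G)<0$. Let $\sigma$ be an involution of $G$ which exchanges $R_+(\gamma)$ and $R_-(\gamma)$ and preserves each torus of $\gamma$. Then there is a taut decomposition of $G$ along a surface $S$ which misses these tori and satisfies $\sigma S=-S$ and $0\ne[S]\in H_2(G,\partial G)$.
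\end{lemma}

\begin{proof}
The $(-1)$-eigenspace of $\sigma$ on $H^*(G;\mathbb Q)$ has Euler characteristic $\chi(G)/2<0$. So there is a non-zero $z\in H^1(G)$ with $\sigma^*z=-z$. An invariant torus is translated by $\sigma$, so $z$ vanishes on it.

We now make the construction of \cite[Theorem 3.13]{Ga1} equivariant. Let $D$ be the double of $G$ along $R=R(\gamma)$. The oriented surface $R$ is norm-minimising in $D$ \cite[Lemma 3.7]{Ga1}. Choose an invariant metric with a very thin neck along $R$, so that $R$ is optimal. Its dual class $\varrho$ and the pull-back $\hat z$ of $z$ under the folding map $D\to G$ are both negated by $\sigma$. For large $k$ the Thurston norm is additive on $\hat z+k\varrho$ and $\varrho$. Apply Lemma \ref{invariant} to $\hat z+k\varrho$ to get $T$, and put $S=T\cap G$. Then $S$ is dual to $2z$ and misses the tori of $\gamma$.

Since $T$ and $R$ are optimal, their intersection curves are essential in both. Their intersection arcs are essential because the boundaries cross coherently. The oriented sum $T+R$ is therefore norm-minimising. No union of its components is null-homologous: otherwise we could exchange the pieces of $T$ and of $R$ in that union, round corners, and reduce the total area. So $D$ cut along $T+R$ is taut. Decomposing it along one product annulus or disk for each component of $T\cap R$ gives $D$ cut along $T\cup R$, which is taut by \cite[Lemma 3.12]{Ga1}. The result of decomposing $G$ along $S$ is a union of components of this manifold.
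\end{proof}

The next lemma is a version for maps of the argument of \cite[\S7]{Sc}. Let $(X,\gamma)$ be a taut sutured manifold whose toral sutures form $\partial Y$, and shrink its annular sutures to curves. A map $f:(Q,\partial Q)\to(X,\partial X)$ from a compact orientable surface is \emph{admissible} if it is $\pi_1$-injective on each component, $f|_{\partial Q}$ is transverse to the sutures, and no component is a sphere, a disk missing the sutures, or an annulus with both ends on $\partial Y$. Its \emph{index} is the number of suture crossings minus $2\chi(Q)$. Each component has non-negative index.

\begin{lemma}\label{descend}
Let $(X,\gamma)\rightsquigarrow(X',\gamma')$ be a taut decomposition along a surface $S$ missing $\partial Y$. An admissible map to $X$ yields one to $X'$ with the same boundary curves on $\partial Y$ and no larger index.
\end{lemma}

\begin{proof}
Among admissible maps to $X$ with these boundary curves and no larger index, choose $f$ transverse to $S$ to minimise first $|f^{-1}(\partial S)|$ and then $|f^{-1}(S)|$. As $S$ is $\pi_1$-injective and $X$ is aspherical, no circle of $f^{-1}(S)$ bounds a disk. Cut $Q$ along $f^{-1}(S)$. Each arc raises $\chi$ by one and creates two suture crossings, so the index is unchanged. It remains to show that no piece is a disk missing the sutures.

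The boundary of such a disk is null-homotopic in $R(\gamma')$, and it alternates between arcs in $S$ and arcs in $R(\gamma)$. The surface $R(\gamma')$ is built from copies of $S$ and pieces of $R(\gamma)$, glued along arcs and essential circles of $\partial S\cap R(\gamma)$. Hence one of the alternating arcs is homotopic, in its piece and relative to its ends, into $\partial S\cap R(\gamma)$.

If this arc lies in $R(\gamma)$, a homotopy of $f$ removes two points of $f^{-1}(\partial S)$ without changing the index. If it lies in $S$, homotope it into $R(\gamma)$ and cut $Q$ along it. This also removes two points, and it lowers the index by $2$. It creates at most one disk missing the sutures, and discarding that disk raises the index by $2$. Both cases contradict minimality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{index}]
We construct a sequence of taut decompositions of $(Y,\partial Y)$ along surfaces missing $\partial Y$, beginning with a closed norm-minimising surface $\Sigma$. At its end each $T_i$ will lie in a component $T_i\times I$ whose other boundary torus carries at least two essential sutures. Their slope is $\delta_i$. For $s=1$ such a sequence is constructed in the proof of \cite[Theorem 1.8]{Ga2}.

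In the other case, obtain $\Sigma$ from Lemma \ref{invariant}. Its components have genus at least $2$ because $Y$ is hyperbolic. We keep the sutured manifold $\sigma$-invariant, with $R_+$ and $R_-$ exchanged, and alternate two operations.

First, we reduce it by decomposing along a maximal family of product disks and annuli. Characteristic submanifold theory, applied to the quotient by $\sigma$, allows us to do so invariantly. (The only relevant choices occur in Seifert pieces, which are solid tori or collars of cusps. The base of an invariant one is rotated through $\pi$, and we use a symmetric family of arcs in it.) Second, if a component $G$ contains some $T_i$ and has $\chi(G)<0$, then it is invariant, and we apply Lemma \ref{step} to it.

Gabai's reduced complexity takes values in a well-ordered set. It does not increase when we decompose tautly along a connected surface and pass to a component. It decreases if the manifold is reduced and the surface is homologically non-trivial (\cite[\S4]{Ga1}, \cite[Theorem 3.5]{FK}). Tautness passes backwards through decompositions \cite[Lemma 0.4]{Ga2}, so we may decompose along the components of $S$ one at a time, starting with a non-trivial one. Hence the process stops.

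Each component $G$ containing some $T_i$ is now bounded by tori, which are incompressible in $Y$ and therefore peripheral. Since $\xi$ vanishes on $G$, we have $G=T_i\times I$. The other boundary torus is $\sigma$-invariant, so it meets both $R_+$ and $R_-$ and carries sutures. These are essential by tautness. This completes the construction.

If $\gamma_i\ne\delta_i$ for all $i$, filling turns each collar into a taut solid torus. Passing tautness backwards through the filled sequence gives (1).

For (2), note that $f$ is admissible of index $-2\chi(Q)$, and apply Lemma \ref{descend} along the sequence. In $T_i\times I$, a component meeting $T_i$ has abelian fundamental group. It is therefore an annulus from a curve $c$ of $f(\partial Q)$ to the other boundary torus. Its index is at least twice the intersection number of $c$ with $\delta_i$. All remaining components have non-negative index.
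\end{proof}

\section{Proof of Theorem \ref{main} when $\pi_1M(\alpha)$ is infinite and $(r,s)\ne(6,2)$}\label{generic}

We return to the cover $Y$ of \S\ref{notflat}. Since $s<r$, the image of $K$ in $\Gamma$ is a rotation of order $r/s$. Each peripheral subgroup of $\pi_1Y$ therefore maps trivially to $\Gamma$. A non-zero homomorphism $L\to\Z$ thus defines a class $\xi\in H^1(Y)$ which vanishes on $\partial Y$.

If $r$ is even, the deck transformation $\sigma$ of order $2$ negates $\xi$. It preserves each boundary torus when $r/s$ is even. So Proposition \ref{index} applies unless $(r,s)=(6,2)$. As $\Sigma$ compresses in the $3$-torus, some $\delta_i$ is the lift of $\beta$.

Since $\pi_1M(\alpha)$ is infinite, some finite cover of $M(\alpha)$ contains an incompressible torus. Isotope it to meet the preimage of the filling solid torus in a minimal number $n$ of meridian disks. Then $n>0$, because $M$ is hyperbolic. The punctured torus that remains is incompressible, and hence $\pi_1$-injective. Projecting it gives a $\pi_1$-injective map of an $n$-punctured torus to $M$, with each boundary curve of slope $\alpha$.

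Let $Q$ be its pull-back to $Y$, so that $-\chi(Q)=rn$. A lift of $\beta$ projects homeomorphically to $\beta$, so its intersection number with $\partial Q$ is $n\Delta$. Proposition \ref{index}(2) gives $n\Delta\le rn$. Hence
\[
r=\Delta=6,
\]
and $\partial Q$ has intersection number zero with each of the other $\delta_i$.

Now $\alpha$ lifts to $Y$ as well, and $s$ is $1$ or $3$. If $s=1$, then $\Sigma$ compresses in the filling along the lift of $\alpha$, since that filling covers $M(\alpha)$. So $\delta_1$ is the lift of both $\alpha$ and $\beta$, which is absurd.

If $s=3$, two of the $\delta_i$ are lifts of $\alpha$. On each torus the lifts of $\alpha$ and $\beta$ have distance $3$. A lift of $F$ has $m/3$ boundary curves on each torus, so Proposition \ref{index}(2) gives $2\cdot(m/3)\cdot3\le m$. This is again a contradiction.

\section{Proof of Theorem \ref{main} when $\Delta=6$}\label{six}

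If $\pi_1M(\alpha)$ is finite, its base is $S^2(2,3,3)$, $S^2(2,3,4)$ or $S^2(2,3,5)$. The order of $H_1(M(\alpha))$ is then, respectively,
\begin{equation}\label{list}
\text{an odd multiple of $3$,\quad twice a number prime to $6$,\quad or prime to $30$.}
\end{equation}
By \eqref{order}, this rules out $\Delta=6$ and $\Delta=8$. So we may assume that $(r,s)=(6,2)$.

The involution $\sigma$ now exchanges the two boundary tori of $Y$, and $Y/\sigma$ is a hyperbolic knot manifold. Both slopes lift to $Y/\sigma$, where they have distance $2$. We keep the names $\alpha$ and $\beta$ for the lifts.

Lemma \ref{invariant} gives a closed, invariant, norm-minimising surface $\Sigma\subset Y$ dual to $2\xi$. The components of $\Sigma/\sigma$ are essential of genus at least $2$, and they compress in both fillings of $Y/\sigma$. By (a), an annulus joins one of them to a slope $\eta$ with $\Delta(\eta,\beta)=1$. After removing trivial intersection curves and passing to a subannulus, its interior misses $\Sigma/\sigma$.

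Its two lifts are disjoint annuli in $Y$ cut along $\Sigma$, one meeting each boundary torus. Twisting along them shows that the filling of this cut manifold along $(\beta+j_1\eta,\beta+j_2\eta)$ is independent of $j_1,j_2\in\Z$. Since $\Sigma$ compresses in $Y(\beta,\beta)=T^3$, it compresses in every $Y(\beta+j_1\eta,\beta+j_2\eta)$.

However, a closed norm-minimising surface in a hyperbolic manifold stays norm-minimising after all but at most one filling of a given boundary torus \cite[Corollary 2.4]{Ga2}. Choose $j_1$ so that $\Sigma$ survives the first filling and the result is hyperbolic. Then choose $j_2$ so that it survives the second. A norm-minimising surface with components of genus at least $2$ is incompressible, so we have a contradiction.

\section{Proof of Theorem \ref{main} when $\Delta\ge7$}\label{seven}

By (c), the maximal cusp has volume at most $18/7<2.62$. Gabai, Haraway, Meyerhoff, Thurston and Yarmola \cite[\S1]{GHMTY} prove that $M$ is then a Dehn filling of a \emph{full necklace manifold} $W$ of the following kind. It is obtained from $\partial M\times I$ by attaching a $1$-handle and a $2$-handle. The attaching curve $c$ of the $2$-handle runs at most seven times over the $1$-handle. Its arcs cut the torus, with the two feet of the $1$-handle removed, into disks.

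Thus $\pi_1W=\langle P,g : w\rangle$, where $w$ has at most seven letters $g^{\pm1}$. The word is read from a necklace of distinct horoballs, so it is cyclically reduced. Call an arc of $c$ a \emph{loop} if both its ends lie on the same foot. The loops are essential in the torus and hence mutually parallel. There are equally many at the two feet.

\begin{lemma}\label{nonsep}
The curve $c$ is non-separating.
\end{lemma}

\begin{proof}
Suppose that $c$ separates. Adjacent strands in the $1$-handle then run in opposite directions, so each foot has a loop. Two of the regions between the loops are annuli $\mathcal A$ and $\mathcal B$ with a foot on each side. Each contains a further arc, since the faces are disks. Each contains at least two, since no face lies on both sides of an arc. So there are six strands, one loop at each foot, and two arcs in each annulus.

Number the strands $0,\dots,5$ cyclically so that, at the first foot, the loop ends on $0,3$ and the arcs of $\mathcal A$ end on $1,2$. An arc of $\mathcal A$ or $\mathcal B$ joins strands of equal parity. Since $c$ is connected, at the second foot the arcs of $\mathcal A$ end on $3,4$ or on $5,0$. These two diagrams are mirror images. In the latter, the arcs in each annulus are parallel, and $c$ traverses the strands in the order $0,2,4,1,5,3$. As $w$ is null-homologous,
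\[
w=g\,a\,g\,b\,g\,l\,g^{-1}a^{-1}g^{-1}b^{-1}g^{-1}l^{-1},
\]
where $q=a^{-1}b$ and $l$ generate $P$. Taking $ga$ as the new generator $g$, the relation becomes $g^2qgl=lgqg^2$. Put $x=l$, $y=g^{-1}l$ and $z=qgl$. Then
\[
\pi_1W=\langle x,y,z : [x,zx^{-1}y],\ [y,xy^{-1}z]\rangle .
\]
This is the Wirtinger presentation of the alternating three-component chain link, with one generator eliminated from each component and the redundant relation omitted. By geometrisation and Mostow rigidity, $W$ is the exterior of that link.

Martelli and Petronio list all its exceptional fillings \cite[Theorem 1.3]{MP}. In their list, two small Seifert slopes on the same hyperbolic knot manifold have distance at most $6$. But $M(\alpha)$ and $M(\beta)$ are both small Seifert, a contradiction.
\end{proof}

So $M$ is the union of $W$ and one solid torus. Let $k$ be the absolute value of $u$ on its core. Let $\partial w\in\Z[t^{\pm1}]$ be the image under $u$ of the Fox derivative $\partial w/\partial g$. Each letter of $w$ contributes one term $\pm t^e$, and we call $e$ the \emph{level} of the letter. The symbol $\doteq$ denotes equality up to sign and powers of the variable.

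\begin{lemma}\label{fox}
We have $k\ge1$ and $\displaystyle\partial w\doteq\Phi(t)\,\frac{t^m-1}{t-1}\,\frac{t^k-1}{t-1}$. In particular $\Phi(1)mk\le7$.
\end{lemma}

\begin{proof}
Suppose that the exponent sum $\partial w(1)$ is zero, so that $w$ has at most six letters. Pairing the sides of the $2$-handle along the $1$-handle gives a singular surface of Euler characteristic at least $-2$ which generates $H_2(W,\partial M)\cong\Z$. This group injects in $H_2(M,\partial M)$, because the second boundary torus of $W$ is homologous to $\partial M$. But non-zero classes in $H_2(M,\partial M)$ have singular Thurston norm at least $m\ge3$. Hence $\partial w(1)\ne0$.

It follows that $W$ is acyclic over $\mathbb Q(t)$, with Milnor torsion $\partial w$. The torsion of the bundle $M$ is $\Phi(t)(t^m-1)/(t-1)^2$. So the solid torus is acyclic too, $k\ge1$, and the gluing formula \cite{Tu} gives the identity. The inequality follows by putting $t=1$.
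\end{proof}

\begin{lemma}
$(r,s)\ne(6,2)$.
\end{lemma}

\begin{proof}
Otherwise $m=4$, $k=1$ and $\partial w\doteq1+t^2+t^3+t^5$. After inverting $w$ if necessary, it has four letters $g$, or five letters $g$ and one letter $g^{-1}$. The integer $u(g)$ is odd, since $P$ and $g$ generate $\pi_1M$. We may assume that $u(g)\equiv1\pmod4$.

Across a loop the level changes by a multiple of $4$. Across each of the four other arcs it changes by a \emph{step} congruent to $1$ modulo $4$. The uncancelled levels are therefore visited in the cyclic order $0,5,2,3$, up to a shift.

Suppose that $w=gp_1gp_2gp_3gp_4$ with $p_i\in P$. The steps are $5,-3,1,-3$. In $PSL_2(\C)$ the elements $gp_i$ are simultaneously conjugate to matrices $\left(\begin{smallmatrix}0&-1\\1&z_i\end{smallmatrix}\right)$, where $z_i$ determines $p_i$. No $z_i$ is zero, since $\pi_1M$ is torsion-free. Multiplying out shows that the product is $\pm I$ only if $z_1=z_3$ and $z_2=z_4$. So opposite steps are equal, which is false.

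Suppose instead that $w$ has six letters. The letter $g^{-1}$ is joined to its neighbours by loops. These three letters have levels congruent modulo $4$, and the other three occupy the other residues. So the term of $g^{-1}$ cancels that of a neighbour. Thus $u$ vanishes on one loop, and hence on both, and the steps are again $5,-3,1,-3$. But the loops have slope $\beta$ and cut the torus into two annuli, and arcs in the same annulus have the same step. There can be only two different steps, a contradiction.
\end{proof}

By \S\ref{generic}, $\pi_1M(\alpha)$ is now finite. Since $\Delta\le8$ \cite{LM}, it follows from \eqref{order} and \eqref{list} that $\Delta=7$. Lemma \ref{fox} and the condition $s<r$ leave
\[
(r,m)=(4,3),\ (6,3),\ (6,4),\ (6,5),\ (6,7),
\]
for which $H_1(M(\alpha))$ has order $126$, $63$, $112$, $175$ and $343$. By \eqref{list}, $r=6$, and either $m=3$ with base $S^2(2,3,3)$, or $m=7$ with base $S^2(2,3,5)$.

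Put $n=7$ in the first case and $n=49$ in the second. For a primitive $n$-th root of unity $\zeta$, the character $\zeta^u$ factors through $\pi_1M(\alpha)$. The core of the $\alpha$-filling has $u$-value $mq$, with $q$ prime to $7$. The $a_i$ are prime to $7$, so $e=u(h)$ is a unit modulo $n$, and the singular fibres have $u$-values $e/a_i$ modulo $n$. Computing the Reidemeister torsion of $M(\alpha)$ from $M$ and from the Seifert structure \cite{Tu} gives
\[
\frac{(\zeta^2-\zeta+1)(\zeta^m-1)}{(\zeta-1)^2(\zeta^{mq}-1)}\doteq\frac{\zeta^e-1}{\prod_i(\zeta^{e/a_i}-1)} .
\]
Write $[a]$ for the function $\zeta\mapsto\log|\zeta^a-1|$ on primitive $n$-th roots. The identity becomes
\begin{equation}\label{franz}
[6]-[1]-[2]-[3]+[m]-[mq]=[e]-[e/a_1]-[e/a_2]-[e/a_3].
\end{equation}
As $n$ is a prime power, the functions $[a]$ with $a\in(\Z/n)^*/\pm1$ are linearly independent \cite[Chapter 8]{Wa}.

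If $m=3$, the left side of \eqref{franz} is $-[2]-[3q]$, while $[e]$ has coefficient $+1$ on the right. This is impossible.

If $m=7$, then $[7a]$ is the sum of the seven functions $[b]$ with $b\equiv a\pmod7$. Unless $q\equiv\pm1\pmod7$, the difference $[7]-[7q]$ involves fourteen basis elements, which the other eight terms cannot cancel. So $[7]=[7q]$. Then \eqref{franz} forces $e=\pm6$ and $e/5=\pm1$ in $\Z/49$, which is false. This completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
By the results quoted in the introduction, one of the fillings, say $M(\alpha)$, is small Seifert. By Theorem \ref{main}, neither filling is toroidal. If $M(\beta)$ is not small Seifert, it is therefore reducible and different from $S^1\times S^2$. Boyer, Culler, Shalen and Zhang \cite{BCSZ} show that $\Delta\le4$ unless the planar surface given by a reducing sphere is a fibre or semi-fibre. So $M(\beta)=P^3\#P^3$ and $b_1(M)=1$. If $M(\alpha)$ is reducible or has finite fundamental group, then $\Delta\le1$ \cite{GL,BGZ2}. Otherwise Assumption \ref{A1} holds, and Proposition \ref{dihedral} with $n=0$ gives $\Delta\le2$.
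\end{proof}

\end{document}
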